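# Algebraic mapping class group rigidity in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we determine the algebraic automorphism group of the $\mathrm{SL}_n(\mathbb C)$-character variety of a closed surface of genus at least 3. It is generated by mapping classes, duality and central characters.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g$. Put $\pi=\pi_1\Sigma$, $G=\mathrm{SL}_n(\mathbb C)$ and
$$X=\operatorname{Hom}(\pi,G)/\!\!/G.$$
Three kinds of automorphisms of $X$ are evident:

- the extended mapping class group $\operatorname{Out}(\pi)$;
- multiplication by central characters $\pi\to\mu_n$;
- the duality $\iota(\rho)=\rho^{-\top}$.

Ivanov's metaconjecture predicts that there are essentially no others.

For $n=2$, where $\iota$ is trivial, Marché and Simon [MS] proved this. Kim [K] extended their theorem to relative automorphisms for punctured surfaces. Earlier, Èl'-Huti [E] and Cantat–Loray [CL] had treated the cubic surfaces that arise in low complexity. All these results concern $\mathrm{SL}_2$. The proofs in [MS, K] rest on the multicurve basis and on the fact that every valuation gives an action on a tree. Both fail for $n\geq 3$, and to my knowledge no case of the following theorem was known.

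**Theorem.** *For all $n\ge3$ and $g\ge3$, the natural map*
$$\operatorname{Hom}(\pi,\mu_n)\rtimes\big(\operatorname{Out}(\pi)\times\langle\iota\rangle\big)\longrightarrow\operatorname{Aut}(X)$$
*is an isomorphism.*

Here $\operatorname{Aut}(X)$ is the full automorphism group of the complex affine variety. No compatibility with a Poisson or real structure is assumed. Genus 2 and punctured surfaces are not treated.

**Method.** Let $\sigma(\rho)=\bar\rho^{-\top}$. The irreducible fixed points of this antiholomorphic involution are representations into the groups $\mathrm{SU}(p,q)$. The main step (§§3–5) shows that a finite-index subgroup of $\operatorname{Aut}(X)$ commutes with $\sigma$. A further finite-index subgroup then preserves the $\mathrm{SU}(n-1,1)$-locus. This group has real rank one, so its degenerations act on trees, and the problem reduces to the curve complex (§6).

The passage from trees to the curve complex follows the idea of [MS]. The chart of §3 is built from Fock–Goncharov coordinates [FG], in the spirit of [BD], and its flows are versions of the eruption flows of [SWZ]. The main step is inspired by two results on cluster varieties, although neither is used in the proof. One is Goncharov and Shen's description of the Donaldson–Thomas transformation by duality [GS], of which Lemma 3.4 is an analogue. The other is theta reciprocity [CMMM].

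## 2. Background

Assume $n,g\ge3$. Write $R=\mathbb C[X]$ and $K=\mathbb C(X)$, and let $\bar K$ be an algebraic closure. Let $T$ be the diagonal torus and $W=S_n$. We identify rational weights and coweights with $\mathfrak t=\{\kappa\in\mathbb Q^n:\sum\kappa_i=0\}$, with its standard inner product. A *curve* is an essential simple closed curve up to isotopy, oriented when necessary.

We use the following known results.

**(F1)** [S; G1; BS, §2]. The varieties $\operatorname{Hom}(\pi,G)$ and $X$ are irreducible and normal, and $\dim X=d:=(2g-2)(n^2-1)$. The smooth locus $X^\circ$ consists of the irreducible representations. Goldman's Poisson bracket on $R$ is symplectic on $X^\circ$, where it is the intersection pairing on $T^*_\rho X=H_1(\Sigma,\mathfrak{sl}_n)$ defined by the trace form. It is preserved by $\iota$ and by complex conjugation. Its symplectic leaves are given by representation type, so it vanishes exactly at the central representations.

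**(F2)** $b_2(X^\circ)\le1$. Indeed, $X^\circ$ is homeomorphic to the moduli space of stable $\mathrm{SL}_n$-Higgs bundles [S]. This contains the cotangent bundle of the moduli space of stable bundles, with complement of codimension at least 2 [F, Theorem II.6]. The latter space has $b_2=1$, since the stack of bundles does [AB] and non-stable bundles have codimension at least 2.

**(F3)** [I]. The automorphism group of the curve complex is $\operatorname{Out}(\pi)$. Every isomorphism between finite-index subgroups of $\operatorname{Out}(\pi)$ is conjugation by an element of $\operatorname{Out}(\pi)$.

**Twists.** For a curve $\gamma$, let $P_\gamma$ be the characteristic polynomial of $\rho(\gamma)$, with coefficients in $R$. Ordering its roots $\lambda_1,\dots,\lambda_n$, where they are distinct, gives a $W$-cover $X_\gamma$ of an open subset of $X$. The torus $T$ acts on $X_\gamma$ by regluing along $\gamma$. By Goldman [G2], with a suitable direction of twisting, a function $h$ of weight $\kappa$ satisfies
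$$\{h,\log\lambda^\mu\}=\langle\kappa,\mu\rangle h.\tag{1}$$
Each $f\in R$ is a finite sum of weight components $f_\kappa$, and its set of weights is $W$-stable. The twist orbits define a distribution $\mathcal D_\gamma$ of rank $n-1$ on an open subset of $X$.

A pants decomposition $C$ likewise gives a $W^C$-cover $X_C$ with an action of $T^C$. Let $R_C\subset R$ be generated by the traces of loops disjoint from $C$.

**Lemma 2.1.** *(a) The cover $X_C$ is irreducible. A generic representation is irreducible on each pair of pants and has finite stabilizer in $T^C$.*

*(b) $\mathcal D_\gamma$ and $\mathcal D_\beta$ are symplectically orthogonal if and only if $i(\gamma,\beta)=0$. In particular, $\mathcal D_\gamma$ determines the unoriented curve $\gamma$.*

*Proof.* (a) On each pair of pants take the cusped Fuchsian representation in $\mathrm{SL}_2$ with boundary traces $-2$. Glue these and apply $\operatorname{Sym}^{n-1}$. The result is irreducible on the pants, and each curve of $C$ has a single Jordan block.

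Whenever $\rho$ is irreducible on the pants, Mayer–Vietoris shows that
$$\bigoplus_{\beta\in C}H^0(\beta,\mathfrak{sl}_n)\to H^1(\Sigma,\mathfrak{sl}_n)$$
is injective. This gives finite stabilizers. By duality it also shows that $X\to(T/W)^C$ is a submersion at our example. The map $T^C\to(T/W)^C$ is totally ramified there, so the monodromy of $X_C$ is all of $W^C$.

(b) Twisting along $\gamma$ preserves the eigenvalues of disjoint curves. If $\beta$ crosses $\gamma$, its trace is unbounded along $\operatorname{Sym}^{n-1}$ of a Fenchel–Nielsen twist about $\gamma$. Finally, a curve is determined by the set of curves disjoint from it. ∎

**Lemma 2.2.** *Let $\varphi\in\operatorname{Aut}(X)$, and suppose that every function in $\varphi^*R_C$ is invariant under twisting along $\gamma$. Then $d\varphi(\mathcal D_\gamma)=\mathcal D_\beta$ for some $\beta\in C$. Locally, the induced map $\mathfrak t_{\mathbb C}\to\mathfrak t_{\mathbb C}$ is constant and rational.*

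*Proof.* For generic $\rho$, the representations with the same characters on the pants as $\varphi(\rho)$ form its $T^C$-orbit. So $\varphi$ induces a morphism $T\to T^C/(\text{finite})$ fixing the identity. Such a morphism is a homomorphism. Its differential is injective and rational, hence locally constant in $\rho$.

The image of the differential is therefore constant on an open subset of the irreducible variety $X_C$. It is $W^C$-stable, because $d\varphi(\mathcal D_\gamma)$ is defined on $X$. The factors of $\mathfrak t^C$ are pairwise non-isomorphic irreducible $W^C$-modules, so the image is one of them. ∎

## 3. A toric chart

### 3.1. Coordinates

Fix a nonseparating curve $\delta$ with eigenvalues $\lambda_i$. Put $L=\mathbb C(X_\delta)$ and $\Delta=\prod_{i\ne j}(\lambda_i-\lambda_j)$. The surface $S=\Sigma\setminus\delta$ has two punctures, $+$ and $-$. The group $\pi$ is an HNN extension of $\pi_1S$ with stable letter $t$, where $\delta$ surrounds $+$ and $t^{-1}\delta t$ surrounds $-$.

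Present $S$ as an ideal $(4g-2)$-gon with opposite sides identified. Its vertices alternate between $+$ and $-$. Choose a centrally symmetric triangulation. The symmetry exchanges the punctures, so they have equal valence and each is the tip of an ear of the polygon. Colour half of the $4g-4$ triangles black and half white.

Let $Y$ be the variety of representations for which $\rho(\delta)$ is diagonal with distinct entries. It is irreducible by (F1) and Lemma 2.1. Its quotient by $T$-conjugation is $X_\delta$. Twisting is $\rho(t)\mapsto z\rho(t)$, and we fix the sign of the bracket so that (1) holds for this action.

Lift the triangulation to the universal cover of $S$, and fix an antidiagonal matrix $J\in\mathrm{SO}_n(\mathbb Z)$. Give the vertices fixed by $\delta$ and by $t^{-1}\delta t$ the frames $1$ and $\rho(t)^{-1}J$. Translating by chosen elements of $\pi_1S$ gives a frame $h_p$ at every vertex $p$. It is an eigenbasis for the holonomy about $p$. Its first $a$ columns have span $F_p^a$ and wedge product $e_p^a$. We call $(e_p^a)_a$ the *decorated flag* at $p$.

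The *minors* of a black triangle with vertices $1,2,3$ are
$$e_1^{a_1}\wedge e_2^{a_2}\wedge e_3^{a_3},\qquad a_1+a_2+a_3=n,\quad 0\le a_i<n.$$
Those with some $a_i=0$ are *edge minors*, and the others are *interior minors*. For a white triangle use the dual frames $h_p^{-\top}J$; this gives the same edge minors up to sign. Changing the lift of an edge or triangle multiplies its minors by monomials in $\lambda$. Choosing one lift of each, we obtain
$$(6g-6)(n-1)+(4g-4)\tbinom{n-1}{2}=d$$
minors.

**Lemma 3.1.** *The minors and $\lambda$ identify the subset of $Y$ where no minor vanishes with $((\mathbb C^*)^d\times T)\setminus\{\Delta=0\}$. After a change of basis, $\rho|_{\pi_1S}$ and the decorated flags extend regularly over the whole torus.*

*Proof.* This is the reconstruction of [FG]. Nonzero edge minors determine a pair of decorated flags up to a unique element of $G$. Put two flags of a triangle in standard opposite position. The remaining minors then determine a triangular frame for the third flag, one entry at a time, and one only divides by minors.

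Gluing along the tree of triangles reconstructs all the decorated flags. Equivariance, with the prescribed monomials in $\lambda$, defines $\rho|_{\pi_1S}$. If $\Delta\ne0$, each decorated flag extends uniquely to an eigenbasis, and this determines $\rho(t)$. ∎

A minor is linear in one vector $e_p^a$ at each vertex it involves. For a monomial in the minors, let $\mu_\pm$ be the sum of the corresponding fundamental weights $\omega_a$ at the puncture $\pm$. Write $\omega_a^*=\omega_{n-a}$. The monomial is conjugation invariant exactly when $\mu_+=\mu_-^*$, and its twist weight is then $\mu_+$.

Let $M$ be the lattice of exponents of conjugation-invariant monomials $\chi^m$ in the minors and $\lambda$. Then
$$L=\mathbb C(M),\qquad R\subset\mathbb C[M][\Delta^{-1}].$$
Write $\operatorname{wt}:M_{\mathbb Q}\to\mathfrak t$ for the twist weight, and embed $\mathfrak t$ in $M_{\mathbb Q}$ by $\mu\mapsto\lambda^\mu$. Call $m$ *positive* if every minor has positive exponent in it. In that case $\operatorname{wt}m$ is strictly dominant.

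The product of all edge minors and the product of all interior minors define elements $m_{\rm e},m_{\rm i}\in M$. For the first, this follows from equal valence. For the second, note that the number of black corners at either puncture equals the number of white corners at the other.

### 3.2. The bracket

A nonzero black minor gives a decomposition $\mathbb C^n=\bigoplus F_i^{a_i}$, with projectors $p_i$. Its *tripod* is the chain with a leg from each vertex $i$ to the centre of the triangle, carrying the traceless part of $p_i$.

Choose "counterclockwise" so that $\rho(\delta)$ is counterclockwise transport about $+$. *Regluing along the tripod* multiplies parallel transport across leg $i$, counterclockwise about its vertex, by $s^{p_i}$, normalized to determinant 1. For white minors, make the same definitions in the dual local system.

**Lemma 3.2.** *(a) There is a nondegenerate rational skew form $\Lambda$ on $M$ such that*
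$$\{\chi^m,\chi^{m'}\}=\Lambda(m,m')\chi^{m+m'}.$$

*(b) On the local system on $S$ with its flags, $\{\log\chi^m,\cdot\}$ acts as the sum of the infinitesimal regluings along the tripods of $m$, with multiplicities.*

*(c) Regluing along one tripod acts on the torus of flag triples of its triangle by a one-parameter subgroup.*

*Proof.* Thicken $\delta$ to an annulus $N$, so that the legs begin on $\partial N$. Every tangent vector is represented by a closed form that is diagonal on $N$. Such a deformation does not move the eigenlines. So, up to one overall sign, $d\log\chi^m$ is integration over the tripods of $m$ together with a chain in $N$ whose coefficients are constant rational diagonal matrices.

The boundary of this chain lies at the feet of the legs, and is strictly triangular for the flag on that side of $N$. The operator $\operatorname{Ad}\rho(\delta)-1$ is invertible on strictly triangular matrices. We can therefore cancel the boundary by strictly triangular chains along the two boundary circles. These pair trivially with diagonal forms, so we obtain a cycle representing $d\log\chi^m$.

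Intersect two such cycles. At a crossing in $N$, both coefficients lie in one Borel subalgebra and have constant diagonal parts. The contribution is therefore constant.

Now take two tripods in one triangle, with labels $(a_i)$ and $(a_i')$. Choose $i$ with $a_i'\le a_i$. Position them with a single crossing, between leg $i$ of the second and a leg $j\ne i$ of the first. Since $p_jp_i'=0$, the contribution is constant. Exchanging the feet at a corner $k$ changes it by a constant, since $\operatorname{tr}(p_kp_k')=\min(a_k,a_k')$.

This proves (a) and (c), nondegeneracy being part of (F1). Poincaré duality gives (b), because the coefficients near each boundary circle preserve its flag. ∎

**Corollary 3.3.** *Every automorphism of $X$ preserves the bracket up to sign.*

*Proof.* On the finite extension $L$, the symplectic form $\omega$ is a constant combination of forms $d\log\chi^m\wedge d\log\chi^{m'}$. So $\omega$ has logarithmic poles on every normal crossings compactification of $X^\circ$, and so does $\varphi^*\omega$. Logarithmic 2-forms inject into $H^2(X^\circ,\mathbb C)$ [D, §3.2]. By (F2), $H^2(X^\circ,\mathbb Z)$ has rank one, so $\varphi^*\omega=\pm\omega$. ∎

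### 3.3. The involution at infinity

For $b\in M_{\mathbb Q}$ define
$$v_b\Big(\sum c_m\chi^m\Big)=\max_{c_m\ne0}\Lambda(b,m),$$
and extend this to quotients. It is the degree in $s$ along the flow of $\{\log\chi^b,\cdot\}$ at time $\log s$. Put $\sigma^*f=\overline{f\circ\sigma}$. This is an antilinear Poisson automorphism of $K$ and of $L$, and $\sigma^*\lambda_i=\lambda_i^{-1}$.

**Lemma 3.4.** *There is a nonempty bounded open set $\mathcal U\subset M_{\mathbb Q}$ of positive elements such that*
$$v_b(\sigma^*\chi^m)=-\Lambda(b,m)\qquad\text{for all } b\in\mathcal U+\mathfrak t,\ m\in M.$$

*Proof.* It suffices to arrange that $v_b(Q)=0$ for every minor $A$, where $Q=A\,\sigma^*A$. By duality we may assume the triangle is black. Number its vertices counterclockwise, modulo 3. Since $\sigma^*A$ is the same minor of the frames $h_p^{-\top}$,
$$Q=\det(\Pi_1+\Pi_2+\Pi_3),$$
where $\Pi_i$ is the spectral projector onto $F_i^{a_i}$ of the holonomy about vertex $i$. In particular $Q$ lies in $L$ and is twist invariant.

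*First flow by $m_{\rm e}$, with $s\to\infty$.* The flags of the triangle stay fixed. The holonomy about $i$ acquires one factor for each edge crossed. On $\bigwedge^{a_i}\mathbb C^n$, after rescaling, these factors tend to projectors onto the same line $\bigwedge^{a_i}F_i^{a_i}$. Their product is the first one applied, which belongs to the edge from $i$ to $i-1$.

Hence $\Pi_i$ tends to the projector $\Pi_i^\infty$ onto $F_i^{a_i}$ along $F_{i-1}^{n-a_i}$, and $Q$ tends to $Q^\infty=\det\sum\Pi_i^\infty$. For an edge minor the sum is block unitriangular, so $Q^\infty=1$.

*Next let $A$ be interior, and reglue along an interior tripod of the same triangle.* Denote the labels of this tripod by $a_i'$, its summands by $E_i$ and its projectors by $p_i$. Each $\Pi_i^\infty$ is unchanged in the sector between legs $i$ and $i-1$. Transporting to one sector gives
$$Q^\infty(s)=\det\big(\Pi_1^\infty+s^{p_1}\Pi_2^\infty s^{-p_1}+s^{-p_3}\Pi_3^\infty s^{p_3}\big).$$
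The projector $\Pi_i^\infty$ preserves $E_i$ and $E_{i-1}$, so its off-diagonal blocks have source $E_{i+1}$. The only effect of $s$ is therefore to multiply the block $E_3\to E_1$ by $s$ and the block $E_1\to E_3$ by $s^{-1}$.

Consider a term of the determinant. For each $i$, its exponent of $s$ equals the number of its entries in the block $E_{i+1}\to E_{i+2}$, minus the number in the reverse block. For some $i$ we have $a_i\le a_i'$. Then $\Pi_i^\infty$ has image in $E_i$, and the block $E_{i+1}\to E_{i+2}$ vanishes. So $Q^\infty(s)$ stays bounded.

If $a'=a$, all three such blocks vanish and the diagonal blocks are identities. In this case $Q^\infty(s)\to1$.

Now $Q^\infty-1$ is a Laurent polynomial on the torus of flag triples. By Lemma 3.2(c), its monomials have degree at most 0 for every interior tripod, and negative degree for one of them. So $Q^\infty\to1$ along the flow of $m_{\rm i}$.

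Thus the initial form of $Q$ for $m_{\rm e}$, followed by $m_{\rm i}$, is 1. It follows that $v_b(Q)=0$ for all $b$ near $m_{\rm e}+\epsilon m_{\rm i}$, for a small fixed $\epsilon>0$. Adding an element of $\mathfrak t$ to $b$ changes nothing, because $Q$ is twist invariant. ∎

### 3.4. Two regularity lemmas

**Lemma 3.5.** *Let $A$ be a conjugation-invariant product of minors, of weight $\mu$. There is $f\in R$ with $f_\mu=A$ whose other weights are below $\mu$ in the dominance order.*

*Proof.* Let $(v_k)$ be a weight basis of the irreducible module of highest weight $\mu$, with $v_0$ the highest vector, and let $(v_k^*)$ be the dual basis. As $A$ is homogeneous in the two decorated flags,
$$A=\Phi\big(\rho|_{\pi_1S};\,v_0\otimes\rho(t)^{-1}v_0^*\big),$$
where $\Phi$ is $G$-invariant, polynomial in its first argument and linear in its second. Take $f=\Phi\big(\rho|_{\pi_1S};\sum_kv_k\otimes\rho(t)^{-1}v_k^*\big)$. ∎

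**Lemma 3.6.** *Let $\kappa$ be a weight of $f\in R$, and let $\alpha$ be the root $\lambda_i/\lambda_j$, with $i<j$. Suppose that $\langle\kappa,\alpha\rangle=0$ and that no other weight of $f$ lies on $\kappa+\mathbb Q\alpha$. Then $f_\kappa$ has no pole along the divisor $D=\{\lambda_i=\lambda_j\}$ of the torus.*

*Proof.* The divisor $D$ is irreducible, since $n\ge3$. We first show that at its generic point both $B_+=\rho(\delta)$ and $B_-=\rho(t^{-1}\delta t)$ have a Jordan block of size 2.

Take an ear with tip at $+$. Its two sides at the tip join $+$ to $-$, so each of their edge minors belongs to $M$. Put the flags of the first side in standard opposite position. An upper unitriangular matrix $U$ carries them to the flags of the second side. Up to $T$-conjugacy $U$ is generic, independently of $\lambda$, because the three sides of the ear are distinct edges.

By Lemma 3.2(b), the flows of these edge minors can replace $B_+$ by $B_+Uz^{-1}U^{-1}z$ for any $z\in T$, without leaving $D$. The $\lambda_i$-eigenspace of this matrix is a line exactly when the triangular matrix
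$$B_+U-\lambda_i z^{-1}Uz$$
has nonzero minor on rows $i,\dots,j-1$ and columns $i+1,\dots,j$. The coefficient of $z_j/z_i$ in this minor is a polynomial in $\lambda$ and $U$. In it, $U_{ij}$ has coefficient $\pm\lambda_i\prod_{i<k<j}(\lambda_k-\lambda_i)\ne0$. This proves the claim for $B_+$, and an ear at $-$ proves it for $B_-$.

Near a generic point of $D$, both $B_\pm$ split holomorphically into $n-2$ eigenlines and an invariant plane. The intertwiner $\rho(t)$ is defined off $D$. It extends holomorphically and invertibly on the lines, and so does its determinant on the plane, because the eigenbases are normalized by the decorations.

By the claim, $B_+$ and $B_-$ have a holomorphic invertible intertwiner $t_0$. Rescale $t_0$ blockwise so that it agrees with $\rho(t)$ on the lines and has the same determinant on the plane. Off $D$, the two gluings then differ by a twist in the coroot direction $\alpha$, which does not change $f_\kappa$.

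For the gluing $t_0$, twisting by $\ker\alpha$ is holomorphic across $D$. By hypothesis $f_\kappa$ is a Fourier coefficient of $f$ for this subtorus, so it is holomorphic. ∎

## 4. Automorphisms that preserve the twist distributions

Let $H=\operatorname{Hom}(\pi,\mu_n)\rtimes\langle\iota\rangle$. This is a finite group.

**Proposition 4.1.** *If $\psi\in\operatorname{Aut}(X)$ preserves $\mathcal D_\gamma$ for every nonseparating curve $\gamma$, then $\psi\in H$.*

*Proof.* *Step 1: eigenvalues.* Fix $\gamma$. Let $\lambda_i$ be the roots of $P_\gamma$ and $u_i$ those of $\psi^*P_\gamma$. By Lemma 2.2, Corollary 3.3 and (1), each $d\log u_i$ is a rational combination of the $d\log\lambda_j$.

These combinations form a $W$-stable set of $n$ distinct nonzero vectors in $\mathfrak t$. After renumbering, this forces $d\log u_i=r\,d\log\lambda_i$ for some $r\in\mathbb Q$. Comparing Galois stabilizers shows that $u_i\in\mathbb C(X_\gamma)$. Since $\lambda_1$ is a coordinate in Lemma 3.1, $r$ is an integer. The same argument for $\psi^{-1}$ gives $r=\pm1$. By Galois symmetry, $u_i=c\lambda_i^r$ with $c$ a constant independent of $i$.

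By (F1), $\psi$ sends the trivial representation to a central one. Composing with a central character, we may assume that it fixes the trivial representation. Then $c=1$, so $\psi^*P_\gamma=P_{\gamma^{r}}$.

*Step 2: signs.* If $\gamma$ and $\beta$ meet once, then $\gamma\beta$ is nonseparating and, by [G2],
$$\pm\{\operatorname{tr}\gamma,\operatorname{tr}\beta\}=\operatorname{tr}(\gamma\beta)-\tfrac1n\operatorname{tr}\gamma\operatorname{tr}\beta .$$
Let $r,r',r''$ be the signs attached to $\gamma,\beta,\gamma\beta$, and let $\epsilon$ be the sign from Corollary 3.3. Applying $\psi^*$ gives
$$\operatorname{tr}\big((\gamma\beta)^{r''}\big)-\tfrac1n\operatorname{tr}\gamma^r\operatorname{tr}\beta^{r'}=\epsilon rr'\Big(\operatorname{tr}(\gamma^r\beta^{r'})-\tfrac1n\operatorname{tr}\gamma^r\operatorname{tr}\beta^{r'}\Big).$$
Compare monomials on diagonal representations. Since $n\ge3$, we get first $\epsilon rr'=1$ and then $r=r'=r''$.

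Any two nonseparating curves are joined by a chain in which consecutive curves meet once. So $r$ is independent of $\gamma$. Composing with $\iota$ if necessary, we may assume that $\psi^*P_\gamma=P_\gamma$ for all nonseparating $\gamma$.

*Step 3: $\psi$ is the identity.* Let $\rho$ be generic and $\rho'=\psi(\rho)$. Take generators of $\pi$ with $\prod a_ib_ia_i^{-1}b_i^{-1}=1$. The words
$$a_ib_i^{k_i}\,a_{i+1}b_{i+1}^{k_{i+1}}\cdots a_jb_j^{k_j}\tag{2}$$
are Dehn twists of the nonseparating curves $a_i\cdots a_j$. So they have the same traces under $\rho$ and $\rho'$. Put $y_i=a_1\cdots a_i$ and $x_i=y_ib_iy_i^{-1}$. For $i=1$, the word (2) is $x_1^{k_1}\cdots x_j^{k_j}y_j$.

The genericity conditions used below are Zariski open. They are satisfied when $\rho(a_i)=1$ and the $\rho(b_i)$ are generic.

Let $p_k$ and $q_l$ be the eigenprojectors of $\rho(x_1)$ and $\rho(x_2)$. The product of an eigenprojector of $\rho(x_3)$ with $\rho(y_3)$ has rank one; write it as $e\otimes\theta$. The traces of (2) determine the matrix with entries $\theta(p_kq_le)$, and this matrix is invertible.

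Hence the vectors $q_le$ and the covectors $\theta p_k$ are bases. The same holds for $\rho'$, with the same pairings. The linear map matching these bases conjugates $\rho'$ to $\rho$ on both $x_1$ and $x_2$. We may therefore assume that they agree there.

The matrices $\rho(x_1^kx_2^l)$ span all $n\times n$ matrices. So $\rho$ and $\rho'$ agree on $y_2$ and on all words $y_2a_3b_3^{k_3}\cdots a_jb_j^{k_j}$. Thus they agree on $b_2$, and on $a_j,b_j$ for $j\ge3$. The matrices $\rho(b_2^ka_3b_3^l)$ also span, so (2) gives agreement on $a_2$. Agreement on $a_1$ and $b_1$ follows. ∎

## 5. The real structure is almost canonical

### 5.1. Bounded valuations

Valuations are trivial on $\mathbb C$, take values in ordered abelian groups, and follow the degree convention $x(f+h)\le\max(x(f),x(h))$. The bracket extends uniquely to $\bar K$. Call a valuation $x$ *bounded* if
$$x(\{f,h\})\le x(f)+x(h)\quad\text{for all }f,h.$$

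A *toric field* is a finite extension $\mathbb C(M')\subset\bar K$ of $K$ whose bracket has the form in Lemma 3.2(a). A valuation on it is *monomial* if the value of each Laurent polynomial is the largest value of its monomials.

**Lemma 5.1.** *(a) Every extension to $\bar K$ of a bounded valuation of $K$ is bounded.*

*(b) A valuation on a toric field is bounded if and only if it is monomial.*

*Proof.* (a) Suppose a derivation $\partial$ of $\bar K$ satisfies $x(\partial f)\le x(f)$ for $f\in K$. The inequality extends to the strict henselization, which is ind-étale and has the same value group. In residue characteristic zero, any further finite extension has a basis of radicals whose values are distinct modulo that group. So the inequality holds on $\bar K$. Apply this to $\partial=\{\log f,\cdot\}$, first for $f\in K$ and then for $f\in\bar K$.

(b) Monomial valuations are clearly bounded. Conversely, by nondegeneracy, each term of a Laurent polynomial is obtained from it by a polynomial in the derivations $\{\log\chi^m,\cdot\}$. These derivations do not increase a bounded valuation. ∎

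In particular, Lemma 3.4 gives
$$v_b\circ\sigma^*=v_{-b}\qquad(b\in\mathcal U+\mathfrak t).\tag{3}$$

Call a bounded valuation $x$ of $\bar K$ *generic* if it has rational rank $d$. On any toric field $\mathbb C(M')$ it takes the leading exponent for a total order on $M'$, and every total order occurs. This identifies its value group with $M'_{\mathbb Q}$.

Some power of any nonzero element is a constant times a monomial times $1+h$, with $x(h)<0$. Boundedness therefore gives
$$\{\log u,\log f\}=\Lambda(x(u),x(f))+(\text{a term of negative value}).$$
So the form $\Lambda$ on the value group does not depend on the toric field. Moreover, writing $\xi_u=\{\log u,\cdot\}$, for every polynomial $p$ we have
$$p(\xi_u)f=p\big(\Lambda(x(u),x(f))\big)\,f+(\text{a term of smaller value}).\tag{4}$$

### 5.2. Transported twists

A *twist polynomial* is a polynomial $P=\varphi^*P_\gamma$, where $\varphi$ is a Poisson automorphism and $\gamma$ is nonseparating. Its splitting field is toric, and its roots are Poisson-commuting monomials in that field.

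For a root $u$, let $w_P^\pm$ be the restriction to $K$ of the monomial valuation $\pm\Lambda(u,\cdot)$. Each $f\in R$ is a finite sum of eigenvectors of $\pm\xi_u$, and $w_P^\pm(f)$ is the largest eigenvalue that occurs. By Galois symmetry this does not depend on $u$. Inverting the roots exchanges $w^+_P$ and $w^-_P$.

By (4), every generic $x$ and every root $u$ satisfy
$$\pm\Lambda(x(u),x(f))\le w_P^\pm(f)\qquad(0\ne f\in R).\tag{5}$$

Let $c_k\in R$ be the elementary symmetric functions of the roots. For any valuation $x$ of $\bar K$, the largest value of a root is
$$r_P(x):=\max_k x(c_k)/k.$$

**Lemma 5.2.** *Let $\tilde w$ extend $w_P^\pm$ to $\bar K$. There are a generic $x$ refining $\tilde w$ and a root $u$ with $x(u)=r_P(x)$ such that $\tilde w(h)=\pm\Lambda(x(u),x(h))$ for all $h\neq 0$.*

*Proof.* The extensions of $w_P^\pm$ to the splitting field are Galois conjugate. So on that field $\tilde w$ equals $\pm\Lambda(u,\cdot)$ for some root $u$. This linear form vanishes on all the roots. Order the monomials first by this form, and break ties so that $u$ is the largest root. Then extend to $\bar K$ compatibly with $\tilde w$. ∎

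We now compare $P$ with the fixed chart $L=\mathbb C(M)$. All weights refer to twisting along $\delta$. Let $\mathcal P$ be the convex hull of the points $\kappa/k$, where $\kappa$ is a weight of $c_k$. This polytope is $W$-stable.

**Lemma 5.3.** *If $\tilde w$ extends $w_P^\pm$ and $\ell=(\tilde w(\lambda_i))_i$, then $\mathcal P=\operatorname{conv}(\pm W\ell)$.*

*Proof.* By (1), $\Lambda(m,\mu)=\langle\operatorname{wt}m,\mu\rangle$ for $\mu\in\mathfrak t$. So Lemma 5.2 gives $\pm\ell=\operatorname{wt}x(u)\in\mathcal P$.

Conversely, let $\kappa$ be a vertex of $\mathcal P$. Order $M$ first by weight, using an order of $\mathfrak t$ for which $\kappa$ is the largest point of $\mathcal P$. The largest root $u$ then has $\operatorname{wt}x(u)=\kappa$. The $\lambda_i$ have weight zero, so we can break ties to put them in any order.

Apply (5) to the $j$-th elementary symmetric function of $\lambda$. It shows that the sum of any $j$ coordinates of $\pm\kappa$ is at most the sum of the $j$ largest coordinates of $\ell$. Hence $\pm\kappa\in\operatorname{conv}(W\ell)$. ∎

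For a rational-valued bounded valuation $w$ of $K$, define
$$\widehat w(b)=\max\{\tilde w(\chi^b):\tilde w\text{ extends }w\text{ to }L\}.$$
This is a maximum of finitely many linear forms on $M_{\mathbb Q}$. Fix a strictly dominant $\eta\in\mathfrak t$.

**Proposition 5.4.** *Let $P$ be a twist polynomial. For all large $N$ and all $b\in\mathcal U+N\eta$,*
$$\widehat{w_P^-}(b)\le r_P(v_b)\qquad\text{and}\qquad r_P(v_{-b})\le\widehat{w_P^+}(b).$$

*Proof of the first inequality.* Choose an extension $\tilde w$ of $w_P^-$ attaining the maximum. For large $N$, its vector $\ell$ is dominant. Take $x,u$ from Lemma 5.2, and $k$ with $k\,x(u)=x(c_k)$. Then $x(c_k)=x(h)$, where $h$ is the component of $c_k$ of weight $-k\ell$.

By Lemma 5.3, $-\ell$ is a vertex of $\mathcal P$. Suppose $\ell_i=\ell_j$, and let $\alpha$ be the corresponding root. By reflection symmetry, no other weight of $c_k$ lies on $-k\ell+\mathbb Q\alpha$. Lemma 3.6 therefore gives $h=h_1/h_2$, where $h_1\in\mathbb C[M]$ and $h_2$ is a product of factors $\lambda_i-\lambda_j$ with $\ell_i>\ell_j$.

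Both $x$ and $v_b$ select the term $\lambda_i$ in each such factor, since $\ell$ is dominant and $\operatorname{wt}b$ is strictly dominant. Also $\Lambda(b,x(h_1))\le v_b(h_1)$. Hence
$$\widehat{w_P^-}(b)=\Lambda(b,x(u))=\tfrac1k\Lambda(b,x(h))\le\tfrac1kv_b(h)\le\tfrac1kv_b(c_k)\le r_P(v_b).$$

*Proof of the second inequality.* Write $w=w_P^+$ and $\mathcal P=\operatorname{conv}(W\ell)$ with $\ell$ dominant. Then $\ell$ is the unique point of $\mathcal P$ maximizing $\langle\cdot,\eta\rangle$.

Order $M$ lexicographically: first by $\langle\operatorname{wt},\eta\rangle$, then by the rest of the weight, then by $\Lambda(\cdot,b)$, and then arbitrarily. Let $x$ be a corresponding generic valuation and $u$ a largest root. For large $N$, uniformly over $\mathcal U$, only the components of the $c_k$ of weight $k\ell$ contribute to $r_P(v_{-b})$. Thus
$$\operatorname{wt}x(u)=\ell,\qquad r_P(v_{-b})=\Lambda(x(u),b).$$
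It remains to show that $\Lambda(x(u),b)\le\widehat w(b)$. By homogeneity we may assume $b\in M$.

The coarsening $v=\operatorname{wt}\circ\,x$ is a bounded valuation. So $\xi_u$ acts on the graded domain $\operatorname{gr}_v\bar K$. Write $[h]$ for the initial form of $h$. If $[h]$ is a finite sum of $\xi_u$-eigenvectors with rational eigenvalues, let $y(h)$ be the largest eigenvalue occurring. The function $y$ is additive on products. It has three further properties.

(i) *For $0\ne f\in R$, the number $y(f)$ is defined, and*
$$\Lambda(x(u),x(f))\le y(f)\le w(f).$$
A polynomial in $\xi_u$ that kills $f$ also kills $[f]$. This gives existence and the upper bound. For the lower bound, apply (4) to the minimal polynomial of $\xi_u$ on $[f]$.

(ii) *$[\lambda^\mu]$ is an eigenvector with eigenvalue $\langle\ell,\mu\rangle$, and $y(\Delta)=w(\Delta)$.*

The derivation $\{\cdot,\log\lambda^\mu\}$ induces zero on the residue field of $v|_L$, and hence on its algebraic extensions. Some power of $u$ is a monomial times a $v$-unit. So $\{\log u,\log\lambda^\mu\}$ has residue $\langle v(u),\mu\rangle=\langle\ell,\mu\rangle$. Both $y(\Delta)$ and $w(\Delta)$ now equal the maximum of $\langle\ell,\mu\rangle$ over the monomials of $\Delta$. For $w$ this uses Lemma 5.1.

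(iii) *$y(\chi^b)$ is defined and is at least $\Lambda(x(u),b)$.*

Since $b$ is positive, Lemma 3.5 gives $[\chi^b]=[f][\lambda^\mu]$ for some $f\in R$ and some $\mu$. Apply (i) and (ii).

Finally, $\chi^b$ is regular on $X_\delta$. So $f_1=\operatorname{Tr}_{L/K}(\chi^b\Delta^k)$ belongs to $R$ for large $k$. Since $\operatorname{wt}b$ is strictly dominant, $[f_1]=[\chi^b\Delta^k]$. Therefore
$$\Lambda(x(u),b)+k\,w(\Delta)\le y(f_1)\le w(f_1)\le\widehat w(b)+k\,w(\Delta).\qquad∎$$

**Theorem 5.5.** *A finite-index subgroup of $\operatorname{Aut}(X)$ commutes with $\sigma$.*

*Proof.* Let $\varphi$ be a Poisson automorphism. Then $\varphi'=\sigma\varphi\sigma$ is another one. For nonseparating $\gamma$, put $P=\varphi^*P_\gamma$ and $P'=\varphi'^*P_\gamma$.

We have $\sigma^*P=\varphi'^*P_{\gamma^{-1}}$. This is a twist polynomial whose roots are the inverses of those of $P'$. Proposition 5.4 and (3) give, for $b\in\mathcal U+N\eta$ with $N$ large,
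$$\widehat{w^+_{P'}}(b)=\widehat{w^-_{\sigma^*P}}(b)\le r_{\sigma^*P}(v_b)=r_P(v_{-b})\le\widehat{w^+_P}(b).$$
Exchanging $\varphi$ and $\varphi'$ gives equality.

Two finite maxima of linear forms that agree on an open set have a linear form in common. The extensions to $L$ are monomial, so $w_P^+$ and $w_{P'}^+$ have a common extension. Hence they are equal.

Thus $\psi=\varphi'\varphi^{-1}$ preserves $w^+_{P_\gamma}$, and with it the ring $\{f\in R:w^+_{P_\gamma}(f)\le0\}$. By $W$-symmetry of weights, this is the ring of invariants of twisting along $\gamma$. The common kernel of its differentials is generically $\mathcal D_\gamma$, because it contains all traces on $\Sigma\setminus\gamma$.

This holds for every nonseparating $\gamma$, so Proposition 4.1 gives $\sigma\varphi\sigma\varphi^{-1}\in H$. Hence $\sigma$ has finitely many conjugates under the Poisson automorphisms. These form a subgroup of index at most 2, by Corollary 3.3. ∎

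## 6. Proof of the main theorem

A point of $(X^\circ)^\sigma$ preserves a nondegenerate Hermitian form, unique up to a real scalar. Its unordered signature is locally constant. The set $(X^\circ)^\sigma$ is semialgebraic, so it has finitely many components.

Let $\Gamma$ be the group of automorphisms that commute with $\sigma$ and preserve each of these components. By Theorem 5.5, $\Gamma$ has finite index in $\operatorname{Aut}(X)$.

**Proposition 6.1.** *For every $\varphi\in\Gamma$ and every curve $\gamma$, there is a curve $\beta$ with $d\varphi(\mathcal D_\gamma)=\mathcal D_\beta$.*

*Proof.* Choose a surjection $\pi\to F_2$ that does not kill $\gamma$. Compose it with a Schottky representation in $\mathrm{SU}(1,1)\subset\mathrm{SU}(n-1,1)$, and perturb. This gives a nonempty open set $\Omega$ of irreducible $\mathrm{SU}(n-1,1)$-characters for which $\rho(\gamma)$ is loxodromic with distinct eigenvalues. The set $\Omega$ is a totally real submanifold of real dimension $d$. Shrinking it, order the eigenvalues continuously so that $|\lambda_1|>1>|\lambda_n|$.

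For $\rho\in\Omega$ and $s>0$, let $\rho_s$ be the twist of $\rho$ by $\operatorname{diag}(s,1,\dots,1,s^{-1})$. It takes values in $\mathrm{SU}(n-1,1)$ and is irreducible for large $s$. By the definition of $\Gamma$, the same holds for $\varphi(\rho_s)$.

By semialgebraic choice, $\varphi(\rho_s)$ has representatives in $\mathrm{SU}(n-1,1)$ whose entries are Puiseux series in $1/s$. These define a representation of $\pi$ into the points of $\mathrm{SU}(n-1,1)$ over a field $\mathbb R((s^{-1/m}))$. The Hermitian form has Witt index one over this field. So the Bruhat–Tits building [BT] is a simplicial tree, and its vertex stabilizers are bounded.

Take an equivariant map from $\widetilde\Sigma$ to this tree, transverse to the midpoints of the edges. The preimage of the midpoints projects to a multicurve, and the group of each complementary component fixes a vertex. Discard trivial and parallel components, and enlarge the multicurve to a pants decomposition $C$. Every function in $R_C$ is then bounded along $\varphi(\rho_s)$ as $s\to\infty$.

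There are countably many pants decompositions. So a single $C$ works for a non-null subset of $\Omega$, and such a subset is Zariski dense in $X_\gamma$. For $f\in\varphi^*R_C$ we have
$$f(\rho_s)=\sum_\kappa f_\kappa(\rho)\,s^{\kappa_1-\kappa_n}.$$
Boundedness on a dense set shows that every weight of $f$ satisfies $\kappa_1\le\kappa_n$. By $W$-symmetry, every weight is zero. Lemma 2.2 now applies. ∎

**Injectivity.** Suppose that an element of the semidirect product acts trivially on $X$. Its mapping class fixes every curve, by Lemma 2.1(b), and so is trivial by (F3). Its central character is trivial because it fixes the trivial representation. Finally, $\iota$ acts nontrivially when $n\ge3$.

**Surjectivity.** By Proposition 6.1, Corollary 3.3 and Lemma 2.1(b), each $\varphi\in\Gamma$ induces an automorphism of the curve complex. By (F3), after composing with a mapping class, $\varphi$ preserves every $\mathcal D_\gamma$. It then lies in $H$, by Proposition 4.1. Consequently $\operatorname{Out}(\pi)$ has finite index in $\operatorname{Aut}(X)$.

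Now let $\varphi\in\operatorname{Aut}(X)$ be arbitrary. Conjugation by $\varphi$ is an isomorphism between two finite-index subgroups of $\operatorname{Out}(\pi)$. By (F3), after composing with a mapping class, $\varphi$ centralizes such a subgroup. In particular, for each $\gamma$ it commutes with a nonzero power $\tau_\gamma^k$ of the Dehn twist.

The map $\tau_\gamma^k$ twists by the element $\operatorname{diag}(\lambda_i)^{\pm k}$. For very general $\rho$, this element generates a Zariski dense subgroup of $T$. The closure of the $\tau_\gamma^k$-orbit of $\rho$ is then the closure of its twist orbit. Hence $\varphi$ preserves every $\mathcal D_\gamma$, and Proposition 4.1 gives $\varphi\in H$. ∎
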